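\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{df}[theo]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1}\ }{\hfill\rule{.2cm}{.2cm}\par\medskip}

\def\P{{\mathbb P}}
\def\esp{{\mathbb E}}
\def\R{{\mathbb R}}
\def\1{{\mathbf 1}}
\def\a{\alpha}
\def\s{\sigma}
\def\z{\zeta}
\def\E{{\cal E}}
\def\bE{\bar{\cal E}}
\def\A{{\cal A}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\J{{\cal J}}
\def\K{{\cal K}}
\def\Z{{\cal Z}}
\def\M{{\mathbf M}}
\def\la{\langle}
\def\ra{\rangle}

\title{Scaling limit and hierarchical aging for the Metropolis dynamics of the GREM}
\author{Claude}
\date{Autonomous unpublished manuscript}

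\begin{document}\maketitle

\begin{abstract}
We study the Metropolis and heat bath dynamics of the Generalized Random Energy Model on the hypercube, with any number $k$ of cascading levels, started from the uniform distribution. At every temperature and on every exponential time scale, with $k$ critical values of each excepted, we find the limit law of the overlaps between the configurations at finitely many times. It is built from nested stable regenerative sets for the levels that are aging, and from Ruelle cascades for the levels that have frozen in equilibrium. We deduce explicit aging functions, the energy reached on each time scale, and the exponential order of the equilibration time.
\end{abstract}

\section{Introduction}

In this paper we determine the long time behavior of the Metropolis dynamics of Derrida's Generalized Random Energy Model (GREM)~\cite{D}. This is the simplest spin glass whose Gibbs measure is organized as a tree with several levels~\cite{R,BK}. Bouchaud and Dean~\cite{BD}, and later Sasaki and Nemoto~\cite{SN}, proposed that such a system ages on several levels of the tree at once, with an exponent for each level. Their arguments start from a trap model, in which the motion on the tree and its renewal structure are postulated. Here both are derived from the single spin flip dynamics.

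Fontes and Mathieu~\cite{FM} proved that the trap model with one level converges to a K-process, and that aging is the short time behavior of that process. Among the further steps they proposed were the passage to the Metropolis dynamics, and the passage to the GREM, where they expected variants of the K-process to appear and to age. These two directions have since been followed separately.

For the Random Energy Model (REM), which is the case $k=1$, aging was first proved for the random hopping dynamics, a time change of the simple random walk~\cite{BBG}. That dynamics was later treated for the $p$-spin models, on time scales where they behave like the REM~\cite{BBC,BG}. The trajectory of the Metropolis dynamics depends on the energies, and this makes it much harder to study. For the REM, \v Cern\'y and Wassmer~\cite{CW} proved that its clock process has a stable limit, and Gayrard~\cite{G} proved the arcsine law for its correlation function.

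With several levels, trap models are well understood. They converge to K-processes on trees~\cite{FGG,FH}, and Gayrard and G\"un~\cite{GG} showed that the model of~\cite{SN} ages according to compositions of stable subordinators. On the hypercube, Fontes and Gayrard~\cite{FG} obtained K-processes, and aging results for them, from a hierarchical random hopping dynamics of the GREM with two levels on its extreme time scales; see also~\cite{FFZ}. For the Metropolis dynamics of the GREM with $k\geq2$, the only rigorous result we know is the bound of Nascimento and Fontes~\cite{NF} on the spectral gap.

Our main result, Theorem~\ref{teo:main}, is a scaling limit for that dynamics, for every $k$. On the time scale $e^{\z N}$ each level is in one of three states, which an explicit recursion determines together with an exponent $\a_j$ for the level. An {\em aging} level keeps finding new and deeper traps. It is renewed at the points of a stable regenerative set, whose index is the product of the exponents of the aging levels at or below it. A {\em frozen} level has reached a low temperature equilibrium inside the current trap of the last aging level above it. It returns again and again to a few states, with weights that are drawn anew each time this trap is left. A {\em fluid} level has reached a high temperature equilibrium. Aging and frozen levels may alternate: in particular the top of the tree can be in equilibrium while the bottom is aging. The limit is constructed in Section~\ref{sec:model}, and the aging functions are given in Corollary~\ref{cor:age}. For $k=1$ we recover the theorem of~\cite{G} on these time scales, with a different proof.

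The escape rate from a trap contains a random factor $e^{o(N)}$ which we cannot compute. With several levels there is a second difficulty. A trap is then a subcube of macroscopic dimension, all of whose sites are on its boundary, and it touches exponentially many other traps. We do not follow trajectories through this landscape. In Section~\ref{sec:dir} we compare the Dirichlet form, up to a factor $1+o(1)$ and a small additive error, with that of a network on a random tree. The unknown factors in this network do not depend on the exact depths of the traps. In Section~\ref{sec:tree} we average over the depths, which makes these factors drop out of the limit; all finite dimensional distributions are handled at once by series and parallel laws with matrix values. Section~\ref{sec:lim} transfers the result to the hypercube.

Several ideas are borrowed. Resampling the depths of the traps with the rest of the environment held fixed comes from~\cite{CW}. Our Poincar\'e inequality uses paths that avoid high energies, as in~\cite{FIKP,CW,NF}. Deducing convergence of resolvents from two variational inequalities is the scheme of Mosco~\cite{M}, and resolvents are used to study metastability in~\cite{LMS}.

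We do not treat the $k$ critical time scales, on which a level stops aging and where ergodic K-processes should be looked for, nor the critical temperatures, nor the non-cascading GREM.

\section{The dynamics and its limit}\label{sec:model}

\subsection{The model}

Fix $k\geq1$ and positive numbers $p_j,a_j$, $1\le j\le k$, with $\sum p_j=1$. Write $N=N_1+\dots+N_k$ with $N_j=p_jN+O(1)$, and let $\Sigma=\prod_j\{-1,1\}^{N_j}$. A {\em node} of level $j$ is a sequence $v=(\s_1,\dots,\s_j)$ of $j$ blocks of spins. We identify it with the subcube formed by its $n_j=2^{N_{j+1}+\dots+N_k}$ extensions. The root $o=\Sigma$ has level $0$, and the nodes of level $k$ are called {\em sites}. We write $v|i$ for the ancestor of $v$ at level $i$, $v^-$ for its parent, and $d$ for the Hamming distance between subsets of $\Sigma$. Paths are nearest neighbor paths of sites.

Let $(E_v)_{v\ne o}$ be independent standard Gaussian variables. The Hamiltonian is $H(\s)=-\sum_j\sqrt{a_jN}\,E_{\s|j}$. We assume that the model is {\em cascading}, that is,
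\begin{equation}\label{eq:casc}
\beta_1<\dots<\beta_k,\qquad\mbox{where }\beta_j=\sqrt{2p_j\log2/a_j}.
\end{equation}
These are the $k$ critical inverse temperatures of the statics. Fix $\beta>0$ different from all of them. For $v$ of level $j$ let
\[
h(v)=\beta\sqrt{a_jN}\,E_v,\qquad S(v)=\sum_{1\le i\le j}h(v|i),\qquad \tau(v)=e^{S(v)} .
\]
Thus $h(v)$ has variance $A_jN$, where $A_j=\beta^2a_j$, and $\tau(\s)=e^{-\beta H(\s)}$.

The process $X$ starts from the uniform distribution on $\Sigma$, and jumps from $\s$ to a neighbor $\eta$ at rate $\mathsf r(S(\eta)-S(\s))$. We assume that $\mathsf r(x)=e^x\mathsf r(-x)$, that $\frac12\le\mathsf r(x)\le1$ for $x\geq0$, and that $\mathsf r(x)\to1$ as $x\to\infty$. This includes the Metropolis rate $1\wedge e^x$ and the heat bath rate $(1+e^{-x})^{-1}$. The conductance $c(\s,\eta)=\tau(\s)\,\mathsf r(S(\eta)-S(\s))$ is symmetric, and
\begin{equation}\label{eq:c}
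\tfrac12\,(\tau(\s)\wedge\tau(\eta))\le c(\s,\eta)\le\tau(\s)\wedge\tau(\eta).
\end{equation}
The {\em overlap} of two sites is $q(\s,\eta)=\max\{j:\s|j=\eta|j\}$.

\subsection{Time scales}

Let $\z>0$, let $t_N$ satisfy $\log t_N=\z N+O(\sqrt N)$, and put $Y(t)=X(t\,t_N)$. Let $\bar\a_j=1\wedge(\beta_j/\beta)$. Starting from $\z_k=\z$, define for $j=k,\dots,1$
\begin{equation}\label{eq:rec}
\a_j=\bar\a_j\wedge\frac{\z_j}{A_j},\qquad \z_{j-1}=\z_j-A_j\a_j\Bigl(1-\frac{\a_j}2\Bigr).
\end{equation}
We also set $\a_0=0$. Each map $\z\mapsto\z_j$ is an increasing bijection of $(0,\infty)$. So for $1\le j\le k$ there is a unique value $\z_j^*$ of $\z$ at which $\z_j=A_j\bar\a_j$. We assume that $\z\notin\{\z_1^*,\dots,\z_k^*\}$.

\begin{df}
Level $j$ is {\em aging} if $\z<\z_j^*$. Otherwise it is {\em frozen} if $\beta>\beta_j$, and {\em fluid} if $\beta<\beta_j$. The set of aging levels is denoted by $\A$.
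\end{df}

The following facts are immediate, the last one from~(\ref{eq:casc}).
\begin{align}
&A_j\a_j\le\z_j,\mbox{ with equality if and only if $j$ is aging;}\label{eq:f1}\\
&A_j\a_j^2/2\le p_j\log2,\mbox{ with equality if and only if $j$ is frozen;}\label{eq:f2}\\
&\a_j=1\mbox{ if and only if $j$ is fluid;}\quad\a_j<\a_{j+1}\mbox{ if $j+1$ is frozen.}\label{eq:f3}
\end{align}

\subsection{Construction}

Let $V_j$, $j\in\A$, be independent stable subordinators of indices $\a_j$. For $j\in\A$, let $j<j'<\dots<j''$ be the aging levels from $j$ on, and let ${\cal R}_j$ be the closed range of $V_{j''}\circ\dots\circ V_{j'}\circ V_j$. This composition is a stable subordinator of index
\begin{equation}\label{eq:rho}
\rho_j=\prod_{i\in\A,\,i\geq j}\a_i.
\end{equation}
The {\em $j$-cells} are the components of $(0,\infty)\setminus{\cal R}_j$; they correspond to the jumps of $V_j$. We declare $(0,\infty)$ to be the only $0$-cell, and single points to be the $(k+1)$-cells. Cells of higher level are contained in cells of lower level, and a fixed $t>0$ almost surely belongs to a $j$-cell for each $j\in\A$.

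Let $j<j'$ be consecutive elements of $\A\cup\{0,k+1\}$. Between them there are frozen levels $j+1,\dots,l$, followed by fluid levels; either list may be empty. Consider the Poisson cascade of~\cite{R} with parameters $\a_{j+1},\dots,\a_l$. Its first generation is a Poisson process on $(0,\infty)$ of intensity $x^{-1-\a_{j+1}}dx$. Each point has as offspring an independent such process with parameter $\a_{j+2}$, and so on. The mass of a branch is the product of its $l-j$ points. The total mass $Z$ is $\a_{j+1}$-stable, so $\esp Z^{\a_j}<\infty$. If $l=j$ there is a single empty branch, and $Z=1$.

Give each $j$-cell an independent copy of this cascade, with its law biased by $Z^{\a_j}$. Each $j'$-cell inside it then chooses a branch, independently, with probability proportional to mass.

\begin{df}\label{df:lim}
For $t\ne t'$, let $j$ be the largest element of $\A\cup\{0\}$ such that $t$ and $t'$ are in the same $j$-cell, and let $j'$ be the next element of $\A\cup\{k+1\}$. The {\em limiting overlap} $q_\infty(t,t')$ is $j$ plus the number of generations shared by the branches that the $j'$-cells of $t$ and $t'$ have chosen.
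\end{df}

\begin{rmk}
The law of $q_\infty$ is invariant under dilations of time. When $k=1$ and the level is aging, the cells describe the sojourns of the K-process at short times; see~\cite{FM,BFGGM}. When all levels are aging, one finds the nested structure of~\cite{GG}. When none is, the configurations at distinct times are independent samples from the limiting Gibbs measure.
\end{rmk}

\section{Dirichlet forms approach}\label{sec:dir}

Let $m(\s)=\tau(\s)/t_N$, and let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\Sigma,m)$. The Dirichlet form of $Y$ on this space is
\[
\E(f)=\sum_{\{\s,\eta\}\ {\rm edge}}c(\s,\eta)(f(\s)-f(\eta))^2 .
\]
We write $\E_v$ for the sum over the edges inside the node $v$.

Below $C$ and $\delta$ are positive constants which do not depend on $N$ and may change from line to line, and $N$ is large. A statement holds {\em eventually} if the probabilities that it fails are summable in $N$. We use scales $s_0<w<s_1<\dots<s_k$ given by
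\[
s_k=N/\log N,\qquad s_{i-1}=s_i^3/N^2\ \ (2\le i\le k),\qquad w=s_1^3/N^2,\qquad s_0=w^3/N^2 .
\]
Each is $N$ divided by a power of $\log N$, and $x=o(y^2/N)$ for any two of them with $x<y$. Factors $\exp((\log N)^C)$ will be absorbed in $e^{s_0}$.

\subsection{Geometry of the landscape}

For $v$ of level $j$, let $v^\circ$ be the set of sites $\s\in v$ such that $|h(\s|i)|\le s_0$ for all $i>j$, and let $f_v$ be the arithmetic mean of $f$ over $v^\circ$. By Chernoff's bound, eventually no node has more than a fraction $1/N$ of children with $|h|>s_0$. Then $|v^\circ|=(1-o(1))n_j$ uniformly in $v$.

\begin{lm}\label{lm:poinc}
Eventually every site has a neighbor in $\Sigma^\circ$, and for all nodes $v$ and all $f$
\[
\sum_{\s\in v}(\tau(\s)\wedge\tau(v))\,(f(\s)-f_v)^2\le e^{(k+1)s_0}\,\E_v(f).
\]
\end{lm}

\begin{pf}
Let $v$ have level $j<k$ and let $\s,\eta\in v$. Let $\gamma$ be the geodesic from $\s$ to $\eta$ that flips coordinates in increasing order. For a coordinate $i$ in block $j+1$, let $\gamma^i$ be the image of $\gamma$ under the flip of $i$. Two distinct images $\gamma^i,\gamma^{i'}$ can meet a common child of $v$ only if $\gamma$ flips $i$ and $i'$ consecutively. So at least $N_{j+1}/2$ of the events $\{\gamma^i\subset v^\circ\}$ are independent. Each fails with probability at most $e^{-\delta s_0^2/N}$, and all fail with probability at most $e^{-\delta s_0^2}$. Hence eventually one of them occurs for every $v,\s,\eta$. This gives the first assertion.

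Adding an edge at each end of such a $\gamma^i$, we get a path from $\s$ to $\eta$ with at most $N+2$ edges. If $\eta\in v^\circ$, its conductances are all at least $\frac12e^{-ks_0}(\tau(\s)\wedge\tau(v))$. For each $i$, a given edge lies on $\gamma^i$ for at most $n_j$ pairs $(\s,\eta)$, and it is an end edge for at most $4n_j$ pairs. By the Cauchy--Schwarz inequality along the paths,
\[
\sum_{\s\in v,\,\eta\in v^\circ}(\tau(\s)\wedge\tau(v))(f(\s)-f(\eta))^2\le 2(N+2)(N+4)\,e^{ks_0}n_j\,\E_v(f).
\]
Divide by $|v^\circ|$ and use Jensen's inequality.
\end{pf}

Let $J=\lceil(N/s_0)^3\rceil$ and $D=(3J)^k$. Both are bounded by a power of $\log N$.

\begin{lm}\label{lm:conf}
Eventually the following holds for $1\le j\le k$. If $S(\s)>S(\s|j-1)+ks_0$ at every site $\s$ of a path, then along this path $\s|j$ stays at distance less than $D$ from its initial value.
\end{lm}

\begin{pf}
Call $v$ {\em high} if $h(v)>s_0$. The probability that some ball of radius $D$, in the set of nodes of some level, contains $J$ high nodes is at most $k2^N(N+1)^{DJ}e^{-\delta Js_0^2/N}$. This is summable, so assume that there is no such ball.

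Let $D_j=(3J)^{k+1-j}$. We show by downward induction that if every site of a path lies in a high node of level at least $j$, then $\s|j$ stays at distance less than $D_j$ from its initial value. This implies the lemma. Suppose that the distance reaches $D_j$. Split $\{0,\dots,D_j-1\}$ into $J$ intervals of $3D_{j+1}$ integers. For each interval there is a subpath along which the distance stays in the interval and crosses it. This subpath has a site whose ancestor of level $j$ is high: that is obvious if $j=k$, and follows from the induction hypothesis if $j<k$. We have found $J$ high nodes of level $j$ in a ball of radius $D$, a contradiction.
\end{pf}

For $v$ of level $j\geq1$, let $\tau^*(v)$ be the maximum of $\tau$ over the nodes of level $j-1$ within distance $2D$ of $v$. For $s\geq ks_0$, let $B_s(v)$ be the set of sites that can be reached from $v$ by a path on which $\tau>e^s\tau^*(v)$ outside $v$.

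\begin{lm}\label{lm:basin}
On the event of Lemma~\ref{lm:conf}, all sites of $B_s(v)$ are within distance $D$ of $v$, the edges leaving $B_s(v)$ have conductance at most $e^s\tau^*(v)$, and $\E(\1_{B_s(v)})\le e^{s+s_0}\tau^*(v)n_j$.
\end{lm}

\begin{pf}
If the first claim failed, there would be a path on which $\tau>e^s\tau^*(v)$ and along which $d(\cdot,v)$ goes from $1$ to $D+1$, staying between these values. On it $\tau(\s|j-1)\le\tau^*(v)$, which contradicts Lemma~\ref{lm:conf}. The other claims follow from~(\ref{eq:c}) and $|B_s(v)|\le(N+1)^Dn_j$.
\end{pf}

\subsection{The tree of traps}

A node $v$ of level $j\ge1$ is {\em regular} if $|h(v)|\le s_j$, and {\em deep} if $|h(v)-A_j\a_jN|\le w$. Deep nodes are irregular. Let $T_0=\{o\}$. Let $T_j$ be the set of deep nodes $v$ of level $j$ such that $v^-\in T_{j-1}$ and all other nodes of level $j$ within distance $3D$ of $v$ are regular. Put $T=\bigcup_jT_j$.

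Let $\F$ be the $\s$-field generated by $T$ and $(h(v))_{v\notin T}$. Changing $h$ on $T$, while keeping these nodes deep, does not change $T$. So given $\F$ the variables $h(v)$, $v\in T\setminus\{o\}$, are independent Gaussian variables conditioned to be deep.

Let $\pi_j$ be the probability that a node of level $j$ is deep. Then $\pi_j=\exp(-A_j\a_j^2N/2+(\a_j+o(1))w)$, and $2^{N_j}\pi_j\geq e^{\delta w}$ by~(\ref{eq:f2}).

\begin{lm}\label{lm:count}
Eventually, for all $j$, every node of $T_{j-1}$ has between $\frac122^{N_j}\pi_j$ and $2\cdot2^{N_j}\pi_j$ children in $T_j$. In that case
\begin{align}
m(v\cap T_k)&\le\tau(v)\,n_j\,e^{-\z_jN+Cw}&&\mbox{for }v\in T_j,\label{eq:mass}\\
\tfrac12\sum_{v\in T_j}\tau(v^-)n_j\le\pi_j\sum_{u\in T_{j-1}}\tau(u)n_{j-1}&\le\Lambda e^{Cw}&&\mbox{for }j\in\A,\label{eq:tot}
\end{align}
where $\Lambda=2^Ne^{-\z_0N}$.
\end{lm}

\begin{pf}
Fix a node of level $j-1$. Each child is deep and has no other irregular node of level $j$ within $3D$ with probability $(1-o(1))\pi_j$. The children can be split into at most $e^{s_0}$ classes within which these events are independent. H\"older's inequality, applied to exponential moments, gives a Chernoff bound $\exp(-\delta e^{-s_0}2^{N_j}\pi_j)$, which survives a union bound over all nodes. Multiplying the bounds on the numbers of children and using~(\ref{eq:rec}) gives~(\ref{eq:mass}). It also gives~(\ref{eq:tot}), since $\z_{j-1}=A_j\a_j^2/2$ for $j\in\A$.
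\end{pf}

Let $\G$ be the space of functions $g$ on $T$ such that $g(v)=g(v^-)$ whenever the level of $v\neq o$ is not aging. In norms and inner products, $g\in\G$ stands for the function on $\Sigma$ that equals $g$ on $T_k$ and $0$ elsewhere. Given positive numbers $\kappa_v$, let
\[
\bE(g)=\sum_{j\in\A}\sum_{v\in T_j}\kappa_v\,(g(v)-g(v^-))^2,\qquad g\in\G.
\]
We write $\Delta$ for $\Lambda e^{-\delta w^2/N}$, with our convention on $\delta$. Here is the main result of this section.

\begin{prop}\label{prop:comp}
One can choose the $\kappa_v$ so that $\bar\kappa_v=\kappa_v/(\tau(v^-)n_j)$, for $v\in T_j$ and $j\in\A$, is $\F$-measurable, and so that eventually the following hold, uniformly in $v,f,g$.
\begin{itemize}
\item[(a)] $|\log\bar\kappa_v|\le Cs_0$.
\item[(b)] For every $f:\Sigma\to\R$ there is $Rf\in\G$ with
\[
Rf(o)=f_o,\qquad\bE(Rf)\le(1+o(1))\E(f),\qquad\|Rf-f\1_{T_k}\|^2\le o(1)\E(f).
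\]
\item[(c)] There is a nonnegative $\chi\in\G$, with $\chi(o)\to0$ and $\bE(\chi)\le\Delta$, such that for every $g\in\G$ with $|g|\le1$ there is $Ig:\Sigma\to\R$ with
\[
(Ig)_o-g(o)\to0,\qquad\E(Ig)^{1/2}\le\bE(g)^{1/2}+\Delta^{1/2},\qquad\|Ig-g\|^2\le\Delta+2\la|g|,\chi\ra.
\]
\end{itemize}
\end{prop}

The proof takes the rest of the section. It is not affected if each conductance is changed by a uniform factor $1+o(1)$. So we assume in it that $c(\s,\eta)=\tau(\s)\wedge\tau(\eta)$ whenever $|S(\s)-S(\eta)|\geq\sqrt N$.

\subsection{Computation of conductances}

Let $v\in T_j$, $j\geq1$, and let $z\ne v$ be a node of level $j$ within $3D$ of $v$. Each ancestor of $z$ is either an ancestor of $v$ or regular. Therefore
\begin{equation}\label{eq:near}
S(z)\le S(v^-)+s_1+\dots+s_j<S(v).
\end{equation}
Applied at the level above, this shows that $\tau^*(v)=\tau(v^-)$. Define the {\em basins} $B(v)=B_{2s_k}(v)$ and $B(o)=\Sigma$. They are nested: $B(v)\subset B_{ks_0}(v)\subset B(v^-)$. Distinct nodes of $T_j$ are more than $3D$ apart, so by Lemma~\ref{lm:basin} their basins are disjoint and not adjacent. Moreover, by~(\ref{eq:near}),
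\begin{equation}\label{eq:irr}
\begin{array}{c}
\mbox{if $\s\notin v$, $d(\s,v)\le D$ and $\tau(\s)>e^{2s_k}\tau(v^-)$,}\\
\mbox{then $\s$ lies in an irregular node of level greater than $j$.}
\end{array}
\end{equation}
This applies to every site of $B(v)\setminus v$.

We recall the reduction of a finite network to a subset $W$ of its vertices (see~\cite{LP}, Chapter 2). For distinct $x,y\in W$, the reduced conductance is $\sum_zc(x,z)P_z(\mbox{the network walk enters $W$ at $y$})$. The energy of a function is at least the energy of its restriction to $W$ for the reduced conductances, with equality if the function is harmonic off $W$.

Fix $j\in\A$ and $u\in T_{j-1}$. Let $\omega(\s)$ be $e^{-(k+2)s_0}$ times the point of the interval $[e^{-2s_k}\tau(u),\tau(u)]$ closest to $\tau(\s)$. Let $v\in T_j$ be a child of $u$. A path $\s^0,\dots,\s^l$ in $u$, $l\geq0$, is a {\em clean path to $v$} if $\s^l$ is its only site in $v$, and if every node other than $v$, of level at least $j$, that contains $\s^l$ or is within distance $1$ of one of $\s^0,\dots,\s^{l-1}$ is regular. We define
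\begin{equation}\label{eq:kappa}
\kappa_v=\sum_{{\rm clean\ paths\ to\ }v}\omega(\s^0)\prod_{t<l}\frac{c(\s^t,\s^{t+1})}{\omega(\s^t)+\sum_{\eta\in u}c(\s^t,\eta)},
\end{equation}
where $c$ vanishes between sites that are not neighbors. An edge from $\s^t$ into $v$ has conductance $\tau(\s^t)$, and if $l=0$ then $\omega(\s^0)=e^{-(k+2)s_0}\tau(u)$. So $\kappa_v/\tau(u)$ involves the values of $h$ at regular nodes only, and $\bar\kappa_v$ is $\F$-measurable.

We compare $\kappa_v$ with a reduced conductance in the following network ${\cal N}_u^+$. Take $B(u)$ with the conductances $c$, join each site $\s$ to an extra vertex $\partial$ by a conductance $\omega(\s)$, and contract $B(v)$ to a point $v$ for each child $v\in T_j$ of $u$. Let $\kappa_v^+$ and $\kappa^+_{vv'}$ be the conductances between $\partial$ and $v$, and between $v$ and $v'$, after reduction to $\partial$ and these points. Let $\varphi_v(\s)$ be the probability that the walk from $\s$ enters this set at $v$. Then
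\begin{equation}\label{eq:kplus}
\kappa_v^+=\sum_{\s\in B(u)}\omega(\s)\varphi_v(\s).
\end{equation}
By~(\ref{eq:irr}), applied to $u$ and to its children, a site $\s^t$, $t<l$, of a clean path is in no basin of level $j$ and has no neighbor in $B(u)\setminus u$. So~(\ref{eq:kappa}) is exactly the contribution of the clean paths to~(\ref{eq:kplus}).

The paths with $l=0$ and $\s^0\in v^\circ$ give a lower bound on $\kappa_v$. The energy in ${\cal N}_u^+$ of the indicator of $B_{ks_0}(v)$ gives an upper bound on $\kappa_v^+$. With Lemma~\ref{lm:basin} we get
\begin{equation}\label{eq:kb}
e^{-Cs_0}\tau(u)n_j\le\kappa_v\le\kappa_v^+\le e^{Cs_0}\tau(u)n_j,
\end{equation}
which proves (a).

\begin{lm}\label{lm:expl}
Eventually, for all $j\in\A$,
\[
\sum_{v\in T_j}(\kappa_v^+-\kappa_v)+\sum_{v\ne v'\in T_j,\ v^-=v'^-}\kappa^+_{vv'}\le\Delta.
\]
\end{lm}

\begin{pf}
Condition on the variables of the levels less than $j$, which determine $T_{j-1}$, and fix $u\in T_{j-1}$. Let $\Omega$ be the event of Lemma~\ref{lm:conf}. Let $U=\Sigma$ if $j=1$, and otherwise
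\[
U=u\cup\{\s:\,d(\s,u)\le D,\ \tau(\s)>e^{2s_k}\tau(u^-)\}.
\]
On $\Omega$, $B(u)$ is the connected component of $u$ in $U$. Consider the discrete time walk on $U\cup\{\partial\}$ with conductances $c$ and $\omega$, killed at $\partial$. Start it at a fixed site within $D$ of $u$, and kill it at once if this site is not in $U$. At each time, including time $0$, the walk {\em inspects} all nodes of level at least $j$ within $D+1$ of its position. Its next step depends only on the variables inspected so far. Hence, after averaging over the environment, the newly inspected variables of each level can be read successively from an i.i.d.\ sequence, these sequences being independent.

We first bound the number of inspections. At a site with $\tau(\s)\le e^s\tau(u)$, $s\ge0$, the walk is killed with probability at least $e^{-s-Cs_0}$. For $i\geq j$, call $\s$ {\em $i$-low} if $S(\s)\le S(\s|i-1)+ks_0$. By~(\ref{eq:near}), $S(\s|j-1)\le S(u)$ on $U$. So the killing probability at an $i$-low site is at least $e^{-Cs_{i-1}}$ if $i=j$, and also if $i>j$ and the ancestors of the site at levels $j,\dots,i-1$ are regular. On $\Omega$, the walk inspects at most $e^{s_0}$ nodes of level $i$ during a stretch of time without $i$-low sites. Let $l'$ be the first time at which it is in an irregular node of level at least $j$, and let $L_i=e^{Cs_{i-1}}$ with $C$ large. We conclude that on $\Omega$, outside an event of probability $e^{-N^2}$, the walk inspects at most $L_j$ nodes of level $j$ in its whole life, and at most $L_i$ nodes of each level $i>j$ up to and including time $l'$.

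Suppose that the walk first enters a basin of a child of $u$ at time $l$, that this basin is $B(v)$, and that its path is not a clean path to $v$. It has then inspected the deep node $v$, and $l'\le l$. We claim that by time $l'$ it has inspected an irregular node other than $v$. If $l'<l$, take the irregular node in which it is at time $l'$. If $l'=l$, then either the path has a site outside $u$ or ends in $B(v)\setminus v$, and we use~(\ref{eq:irr}), or it violates the regularity condition in the definition of a clean path. A union bound over the positions of the two nodes in the i.i.d.\ sequences shows that this event, intersected with $\Omega$, has probability at most
\[
e^{-N^2}+L_j\pi_j\sum_{i\geq j}2L_i\,e^{-s_i^2/(2A_iN)}\le\pi_j\,e^{-\delta s_1^2/N}.
\]
There are at most $e^{s_0}n_{j-1}$ starting sites, and $\omega\le\tau(u)$. So the sum of $(\kappa_v^+-\kappa_v)\1_\Omega$ over the children of $u$ has mean at most $\tau(u)n_{j-1}\pi_je^{-\delta s_1^2/N}$.

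Next, $\sum_{v'}\kappa^+_{vv'}$ is the sum of $c(\s,\eta)\sum_{v'\ne v}\varphi_{v'}(\eta)$ over the edges from $\s\in B(v)$ to $\eta\in B(u)\setminus B(v)$. Here $c(\s,\eta)\le e^{2s_k}\tau(u)$. A walk from $\eta$ that reaches $B(v')$ inspects two deep nodes of level $j$. On $\Omega$ this has probability at most $e^{-N^2}+(L_j\pi_j)^2$. Since $\pi_j\le e^{-\delta N}$, the sum of $\kappa^+_{vv'}\1_\Omega$ over pairs of children of $u$ has mean at most $\tau(u)n_{j-1}\pi_je^{-\delta N}$.

Sum over $u$ with~(\ref{eq:tot}) and apply Markov's inequality, recalling that $w=o(s_1^2/N)$.
\end{pf}

\subsection{Removing the other traps}

The sites outside $T_k$ may carry much more mass than $T_k$. We show that almost all of this mass can be enclosed in a set which is hard to enter.

\begin{lm}\label{lm:cut}
Eventually there is a set $\Z\subset\Sigma$, empty if $\A=\emptyset$, such that
\[
|\Z|+\E(\1_\Z)+m(\Sigma\setminus(\Z\cup T_k))\le\Delta.
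\]
\end{lm}

\begin{pf}
Let $r_i=2^{k-i+1}D$. A {\em chain} of length $j$ is a sequence of nodes $z_0=o,z_1,\dots,z_j$, where $z_i$ has level $i$ and $d(z_{i-1},z_i)\le r_i$. Its {\em weight} is $\exp\sum_{i\geq1}h(z_i)$. It is {\em dominant} if each $z_{i-1}$ maximizes $\tau$ among the nodes of level $i-1$ within $r_i$ of $z_i$. Almost surely each node $z$ ends exactly one dominant chain, and by induction the weight of this chain is at least $\tau(z)$.

Let $\vartheta_j(x)=1\wedge x$ if $j\in\A$, and $\vartheta_j(x)=x$ otherwise. Put $x(z)=1/t_N$ and $y(z)=0$ at level $k$. For $z$ of level $j-1$ put
\begin{align*}
x(z)&=2^{-N_j}\sum_{z'}\vartheta_j\bigl(e^{h(z')}x(z')\bigr),\\
y(z)&=2^{-N_j}\sum_{z'\ {\rm deep}}\vartheta_j\bigl(e^{h(z')}y(z')\bigr)+2^{-N_j}\sum_{z'\ {\rm not\ deep}}\vartheta_j\bigl(e^{h(z')}x(z')\bigr).
\end{align*}
Here $z'$ runs over the nodes of level $j$ within $r_j$ of $z$, of which there are at most $e^{s_0}2^{N_j}$.

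Let $\gamma_j=\a_{j+1}$ if $j<k$ and level $j+1$ is frozen, and $\gamma_j=1$ otherwise. We claim that at level $j$
\begin{equation}\label{eq:mom}
(\esp x^{\gamma_j})^{1/\gamma_j}\le e^{-\z_jN+Cs_0},\qquad(\esp y^{\gamma_j})^{1/\gamma_j}\le e^{-\z_jN-\delta w^2/N}.
\end{equation}
This is clear for $j=k$. Assume it for $j$, and write $\gamma=\gamma_{j-1}$, $\a=\a_j$. In all three states of level $j$ we have $\vartheta_j(x)^\gamma\le x^\a$. Also $\a\le\gamma_j$ by~(\ref{eq:f3}), and $h(z')$ is independent of $x(z')$ and $y(z')$. By subadditivity of $t\mapsto t^\gamma$ and Jensen's inequality,
\[
\esp x(z)^\gamma\le\exp\bigl(N[(1-\gamma)p_j\log2+A_j\a^2/2-\a\z_j]+Cs_0\bigr).
\]
By~(\ref{eq:rec})--(\ref{eq:f3}), the square bracket equals $-\gamma\z_{j-1}$ in each of the three states. The same computation applies to $y$. In its first sum we gain a factor $e^{-\delta w^2/N}$ from the induction hypothesis. In the second we gain it from $\esp(e^{\a h};|h-A_j\a N|>w)\le2e^{-w^2/(2A_jN)}\esp e^{\a h}$. Since $s_0=o(w^2/N)$, this proves~(\ref{eq:mom}). By Markov's inequality, $2^Ny(o)\le\Delta$ eventually.

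Expand $2^Ny(o)$ along chains, and {\em stop} a chain when the minimum in some $\vartheta_j$, $j\in\A$, equals $1$. A chain stopped at $z_j$ contributes $n_j$ times the weight of $z_0,\dots,z_{j-1}$. A chain of length $k$ which is not stopped, and in which some $z_i$, $i\ge1$, is not deep, contributes its weight divided by $t_N$.

Let $\Z$ be the union of the sets $B_{ks_0}(v)$, where $z_0,\dots,z_j$ runs over the stopped dominant chains and $v$ over the nodes of level $j$ within $r_j-2D$ of $z_j$. For such $v$ we have $e^{-ks_0}\le\tau^*(v)\le\tau(z_{j-1})$, the first inequality because every site has a neighbor in $\Sigma^\circ$. So Lemma~\ref{lm:basin} gives $|\Z|+\E(\1_\Z)\le e^{Cs_0}2^Ny(o)$. If the dominant chain of a site $\s$ is stopped at $z_j$, then $d(\s,z_j)\le r_{j+1}+\dots+r_k=r_j-2D$, and $\s\in\Z$. Hence the sites outside $\Z$ whose dominant chain is not entirely deep have total mass at most $2^Ny(o)$.

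It remains to treat the sites $\s\notin T_k$ whose dominant chain is entirely deep. The total weight of the entirely deep chains of length $k$ has mean at most $t_N\Lambda e^{Cw}$. Call such a chain {\em crowded} if some $z_i$ has another irregular node of level $i$ within $r_0$. By independence, the crowded chains have mean total weight at most $t_N\Lambda e^{Cw-\delta s_1^2/N}$. If the chain of $\s$ is not crowded, then each $\s|i$ is either $z_i$ or regular. The second case occurs for some $i$, because $\s\notin T_k$. So $\tau(\s)$ is at most $e^{-\delta N}$ times the weight of the chain. Markov's inequality completes the proof.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop:comp}(b)]
Define $Rf\in\G$ by $Rf(o)=f_o$ and $Rf(v)-Rf(v^-)=f_v-f_{v^-}$ at the aging levels.

Let $j\in\A$ and $u\in T_{j-1}$. Call $\s\in u$ {\em plain} if its ancestors of level at least $j$ are regular, except possibly for one in $T_j$. Form a network ${\cal N}^-_u$ on $u\cup\{\partial\}$ as follows. Keep the edges of $u$ that touch no node of $T_j$. Keep an edge from a node of $T_j$ to a site of $u$ outside these nodes if both its ends are plain. Join the plain sites to $\partial$ by the conductances $\omega$. Finally contract each child $v\in T_j$ to a point.

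The clean paths have the same weights in ${\cal N}_u^-$ as in~(\ref{eq:kappa}). So after reduction to $\partial$ and the contracted points, the conductance between $\partial$ and $v$ is at least $\kappa_v$. Thus $\sum_v\kappa_v(f_v-f_u)^2$ is at most the energy in ${\cal N}^-_u$ of the function equal to $f_u$ at $\partial$, to $f_v$ on each $v$, and to $f$ elsewhere.

In this energy let us replace $f_v$ by $f(\s)$ at each plain $\s\in v$. The edges kept at $\s$ have total conductance at most $(N+1)e^{2s_k}\tau(u)\le e^{-\delta N}(\tau(\s)\wedge\tau(v))$. So by Lemma~\ref{lm:poinc} the change of function has energy at most $e^{-\delta N}\E_u(f)$. After the replacement, the edges to $\partial$ contribute at most $e^{-s_0}\E_u(f)$, by the same lemma, since $\omega=e^{-(k+2)s_0}(\tau\wedge\tau(u))$ at plain sites. The other edges contribute their terms in $\E(f)$. These edges lie in $u$ but in none of its children in $T$, so no edge is used for two nodes $u$. Also $\sum_u\E_u(f)\le k\E(f)$. Summing over $u$ and using the triangle inequality, we get $\bE(Rf)\le(1+o(1))\E(f)$.

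For $\s\in T_k$, $f(\s)-Rf(\s)$ is the sum of $f_v-f_{v^-}$ over the ancestors $v$ of $\s$ at the levels $j\notin\A$, $1\le j\le k$. For such $v$, (\ref{eq:mass}) and~(\ref{eq:f1}) give $m(v\cap T_k)\le e^{-\delta N}\tau(v^-)n_j$. Since $\tau\geq\tau(v^-)$ on $v^\circ$, Jensen's inequality and Lemma~\ref{lm:poinc} give $\sum_v\tau(u)n_j(f_v-f_u)^2\le e^{Cs_0}\E_u(f)$, the sum being over the children $v\in T_j$ of $u$. The last bound in (b) follows.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop:comp}(c)]
Extend $\varphi_v$ by $0$ outside $B(v^-)$, and put
\[
G_j=\sum_{v\in T_j}(g(v)-g(v^-))\varphi_v,\qquad G=g(o)+\sum_{j\in\A}G_j,\qquad Ig=G\,\1_{\Sigma\setminus\Z}.
\]
Then $|G|\le2k+1$, and $G=g$ on $T_k$. By~(\ref{eq:kplus}), (\ref{eq:kb}) and the lower bound on $\omega$,
\begin{equation}\label{eq:l1}
\sum_\s\varphi_v(\s)\le e^{3s_k}n_j .
\end{equation}
With~(\ref{eq:tot}) and $\tau(v^-)\geq1$, this gives $\sum_\s|G(\s)-g(o)|\le e^{4s_k}\Lambda=o(2^N)$. As $|\Z|=o(2^N)$, we get $(Ig)_o-g(o)\to0$.

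The edges along which $G_j$ varies are of two kinds. Those of the first kind lie in a basin $B(u)$, $u\in T_{j-1}$, and in no basin of level $j$. By nesting, no edge is of the first kind for two values of $j$. On $B(u)$, $G_j$ is the harmonic extension in ${\cal N}_u^+$ of the values $g(v)-g(u)$ at the points $v$ and $0$ at $\partial$. By Lemma~\ref{lm:expl}, the energies of the $G_j$ on their edges of the first kind therefore add up to at most $\bE(g)+4\Delta$.

The edges of the second kind leave some $B(u)$, $u\in T_{j-1}$, $j\ge2$. They have conductance at most $e^{2s_k}\tau(u^-)\le e^{-\delta N}\tau(u)$. At their outer end $G_j=0$, and at their inner end $G_j^2\le4\sum_v\varphi_v$. By~(\ref{eq:l1}) and~(\ref{eq:tot}), the energy of $G_j$ on these edges is at most $e^{-\delta N}\Lambda$. The triangle inequality now gives $\E(G)^{1/2}\le\bE(g)^{1/2}+\Delta^{1/2}$. The same bound holds for $Ig$, because $\E(Ig)\le\E(G)+C\E(\1_\Z)$.

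Finally let $\chi=|R\1_\Z|$. By (b) and Lemma~\ref{lm:cut}, $\chi(o)\to0$, $\bE(\chi)\le\Delta$, and the sites of $\Z\cap T_k$ where $\chi<\frac12$ have mass at most $\Delta$. Hence
\[
\|Ig-g\|^2\le Cm(\Sigma\setminus(\Z\cup T_k))+\|g\1_\Z\|^2\le\Delta+2\la|g|,\chi\ra,
\]
as required.
\end{pf}

\section{Averaging on the tree}\label{sec:tree}

For $\lambda>0$ let
\[
\psi(\lambda)=\min\{\bE(g)+\lambda\|g\|^2:\ g\in\G,\ g(o)=1\},\qquad\psi=\psi(1).
\]
This plays the role of the sum $\sum_x\lambda\gamma(x)/(1+\lambda\gamma(x))$ in the Green function of the K-process~\cite{FM}. Fix $n\geq1$, numbers $\lambda_1,\dots,\lambda_n>0$ and functions $g_1,\dots,g_n:\Sigma\to[-1,1]$. Define $\bar y_1,\dots,\bar y_n\in\G$ by requiring that, for all $g\in\G$,
\begin{equation}\label{eq:ybar}
\bE(\bar y_i,g)+\lambda_i\la\bar y_i,g\ra=\bar\ell_i(g),\qquad
\bar\ell_1(g)=\psi\,g(o),\quad\bar\ell_{i+1}(g)=\lambda_i\la g_i\bar y_i,g\ra .
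\end{equation}
We want the limit of
\[
\bar\Phi_N=\lambda_n\la g_n\bar y_n,1\ra/\psi .
\]
Let ${\bf t}_1<\dots<{\bf t}_n$ be the partial sums of independent exponential variables of rates $\lambda_1,\dots,\lambda_n$, independent of everything else. In the next section $\bar\Phi_N$ will approximate the expectation of $\prod_ig_i(Y({\bf t}_i))$.

To detect overlaps we take the $g_i$ random. Give the nodes independent {\em marks} $\xi(v)$, uniform in a fixed finite set, and let $g_i(\s)$ be a fixed function, also written $g_i$, of $(\xi(\s|1),\dots,\xi(\s|k))$. We mark the limiting object as well. Each cell of an aging level, and each point of each cascade, receives an independent mark. For a fluid level, each cell of the next level in $\A\cup\{k+1\}$ receives a further independent mark. In this way each time $t$ has a vector $\xi(t)$ of $k$ marks. Those of level $j$ at times $t$ and $t'$ are the same variable if $q_\infty(t,t')\geq j$, and distinct variables otherwise.

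\begin{prop}\label{prop:tree}
Let $\rho=\prod_{j\in\A}\a_j$. Averaging over the environment and the marks,
\begin{equation}\label{eq:treelim}
\esp\,\bar\Phi_N\to\esp\prod_ig_i(\xi({\bf t}_i)).
\end{equation}
Moreover $|\log(\psi/\Lambda)|\le Cs_0$ with probability tending to one, and $\psi(\lambda)/\psi\to\lambda^\rho$ in probability for each $\lambda>0$. If level $1$ is not frozen, these two statements hold almost surely, and $\bar\Phi_N$ converges almost surely to the right hand side of~(\ref{eq:treelim}).
\end{prop}

We begin by solving~(\ref{eq:ybar}). Let $\K$ be the cone of upper triangular real matrices of size $n+1$ whose last row is zero and which satisfy $\sum_{b>a}|M_{ab}|\le M_{aa}$ for all $a$. Let $|M|$ be the maximal absolute row sum. For $M\in\K$, diagonal dominance gives $|(1+M)^{-1}|\le1$ and $|e^{-lM}|\le1$ for $l\geq0$. So $F(M)=1-(1+M)^{-1}$ maps $\K$ to itself, and $|F(M)|\le2\wedge|M|$. For $0<\a<1$ put
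\begin{equation}\label{eq:pow}
M^{[\a]}=\int_\R F(e^yM)e^{-\a y}\,dy=\Gamma(1+\a)\int_0^\infty(1-e^{-lM})\,l^{-1-\a}\,dl .
\end{equation}
The equality comes from $F(M)=\int_0^\infty(1-e^{-lM})e^{-l}dl$. The map $M\mapsto M^{[\a]}$ is homogeneous of degree $\a$.

If the first $n$ diagonal entries of $M\in\K$ are positive, let $\mathsf P(M)=\lim_{l\to\infty}(e^{-lM})_{1,n+1}$. This is the unique number such that $(1,0,\dots,0,-\mathsf P(M))$ is in the row space of $M$. The function $\mathsf P$ is continuous, bounded by $1$, and invariant under multiplication of $M$ by positive scalars.

Let $\mathsf K\in\K$ have the entries $\mathsf K_{ii}=\lambda_i$ and $\mathsf K_{i,i+1}=-\lambda_ig_i$ for $i\le n$, and no other nonzero entries. Put $\Psi_\s=m(\s)\mathsf K(\s)$ for $\s\in T_k$. For $u\in T_{j-1}$, summing over its children $v\in T_j$, put
\begin{equation}\label{eq:psi}
\Psi_u=\sum_v\kappa_vF(\Psi_v/\kappa_v)\ \mbox{ if }j\in\A,\qquad\Psi_u=\sum_v\Psi_v\ \mbox{ otherwise}.
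\end{equation}

\begin{lm}\label{lm:alg}
We have $(\Psi_o)_{ii}=\psi(\lambda_i)$ for $i\le n$, and $\bar\Phi_N=\mathsf P(\Psi_o)$.
\end{lm}

\begin{pf}
On the diagonal, (\ref{eq:psi}) consists of the series and parallel laws, which gives the first claim. Let $\bar y$ be the row vector $(\bar y_1,\dots,\bar y_n,0)$. We show from the leaves upward that
\[
\sum_{\s\in v\cap T_k}m(\s)\bar y(\s)\mathsf K(\s)=\bar y(v)\Psi_v .
\]
The step is clear at levels that are not aging. At an aging level, test~(\ref{eq:ybar}) with the indicator of the subtree of $v$. We find that $\bar y(v)(\kappa_v+\Psi_v)$ and $\kappa_v\bar y(v^-)$ agree in their first $n$ coordinates. Multiplying by $F(\Psi_v/\kappa_v)$, whose last row is zero, gives $\bar y(v)\Psi_v=\bar y(v^-)\kappa_vF(\Psi_v/\kappa_v)$, as needed. Finally, testing with the constant $1$ gives $\bar y(o)\Psi_o=\psi\cdot(1,0,\dots,0,-\bar\Phi_N)$.
\end{pf}

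Define matrices $\M_j$, possibly random, which depend on the marks $\xi_1,\dots,\xi_j$ as parameters. Let $\M_k=\mathsf K$ and
\begin{equation}\label{eq:limrec}
\M_{j-1}=\begin{cases}\esp\,\M_j^{[\a_j]},&\mbox{if $j$ is aging},\\
\esp\,\M_j,&\mbox{if $j$ is fluid},\\
\sum_i\eta_i\M_j^{(i)},&\mbox{if $j$ is frozen}.\end{cases}
\end{equation}
On the right $\xi_1,\dots,\xi_{j-1}$ are fixed and $\xi_j$ is uniform. The $\M_j^{(i)}$ are independent copies of $\M_j$, each with its own $\xi_j$, and $(\eta_i)$ is an independent Poisson process of intensity $x^{-1-\a_j}dx$.

In the next lemma everything is conditional on $\F$ and on the marks of $v$ and its ancestors. We assume the bounds on the numbers of children in Lemma~\ref{lm:count} and the bounds of Proposition~\ref{prop:comp}(a). These conditions are $\F$-measurable, and the conclusions are uniform under them.

\begin{lm}\label{lm:ind}
There are $\F$-measurable numbers $b_v=e^{-\z_jN+O(s_0)}$, $v\in T_j$, such that $M_v=\Psi_v/(\tau(v)n_jb_v)$ converges in law to $\M_j$, uniformly in $v$. If $j<k$ and level $j+1$ is frozen, then $\esp|M_v|^\gamma$ is bounded for each $0<\gamma<\a_{j+1}$. Otherwise $\esp M_v\to\M_j$ and $\esp|M_v-\esp M_v|^2\le e^{-\delta N}$.
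\end{lm}

\begin{pf}
At level $k$ take $b_v=1/t_N$. Assume the statement at level $j$, let $u\in T_{j-1}$, and write $\a=\a_j$, $A=A_j$. Sums below are over the children $v\in T_j$ of $u$, whose marks are now random. The variables $h(v)$ and $M_v$ are all independent, because the $\bar\kappa$ are $\F$-measurable and so $M_v$ involves only the depths of the strict descendants of $v$. By~(\ref{eq:psi}),
\[
b_uM_u=2^{-N_j}\sum_v\bar\kappa_vF\bigl(e^{h(v)}b_vM_v/\bar\kappa_v\bigr)\quad\mbox{or}\quad b_uM_u=2^{-N_j}\sum_ve^{h(v)}b_vM_v,
\]
according to whether $j$ is aging or not.

Let $\nu$ be the conditional density of $h(v)$. On its support $[A\a N-w,A\a N+w]$ we have, uniformly,
\begin{equation}\label{eq:dens}
(\log\nu)'=-\a+o(1),\qquad\pi_j\,\nu(A\a N)=e^{-A\a^2N/2+O(\log N)}.
\end{equation}
Suppose first that $\a<1$. By~(\ref{eq:f3}) and the induction hypothesis, $\esp|M_v|^\gamma$ is bounded for some $\gamma\in(\a,1)$. Let $x_v=A\a N+O(s_0)$. Then $\nu(x_v+y)/\nu(x_v)$ tends to $e^{-\a y}$, and for any $\epsilon>0$ it is bounded by $e^{-\a y+\epsilon|y|}$ when $N$ is large. Also $\esp(1\wedge e^y|M_v|)\le C(1\wedge e^{\gamma y})$. By dominated convergence, for every continuous $\phi$ on $\K$ with $|\phi(M)|\le C(1\wedge|M|)$,
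\begin{equation}\label{eq:key}
\frac{\esp\,\phi(e^{h(v)-x_v}M_v)}{\nu(x_v)}\to\int_\R\esp\,\phi(e^y\M_j)\,e^{-\a y}\,dy
\end{equation}
uniformly in $v$. The same bounds give, for $t\geq1$ and small $\epsilon$,
\begin{equation}\label{eq:tail}
\esp\bigl(1\wedge t^{-1}e^{h(v)-x_v}|M_v|\bigr)\le C_\epsilon\,\nu(x_v)\,t^{-\a+\epsilon}.
\end{equation}

{\em Aging level.} Take $x_v=\log(\bar\kappa_v/b_v)$, which is $A\a N+O(s_0)$ by~(\ref{eq:f1}), and $b_u=2^{-N_j}\sum_v\bar\kappa_v\nu(x_v)$. By~(\ref{eq:dens}), $b_u=e^{-A\a^2N/2+O(s_0)}=e^{-\z_{j-1}N+O(s_0)}$. By~(\ref{eq:key}) with $\phi=F$, $\esp M_u\to\M_{j-1}$. Each summand of $M_u$ has norm at most $2^{1-N_j}\bar\kappa_v/b_u\le e^{-\delta N}$, by~(\ref{eq:f2}). The sum of the expected norms is bounded, by~(\ref{eq:tail}). This gives the bound on the variance.

{\em Frozen level.} Put $x_v=\log(2^{N_j}b_u/b_v)$, so that $M_u=\sum_ve^{h(v)-x_v}M_v$. If $b_u=e^{-\z_{j-1}N+y}$, then $x_v=A\a N+y+O(s_0)$ by~(\ref{eq:rec}) and~(\ref{eq:f2}). By~(\ref{eq:dens}) and the intermediate value theorem, we can choose $y=O(s_0)$ so that $\sum_v\nu(x_v)=1$. As $u$ has at least $e^{\delta w}$ children, $\max_v\nu(x_v)\le e^{Cs_0-\delta w}\to0$. Apply~(\ref{eq:key}) to $\phi=e^{iL}-1$, with $L$ a real linear form. It shows that the characteristic function of $M_u$ converges to that of the Poisson sum in~(\ref{eq:limrec}). Summing~(\ref{eq:tail}) over $v$ gives $\P(|M_u|>t)\le C_\epsilon t^{-\a+\epsilon}$, and hence the moment bounds.

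{\em Fluid level.} Now $\a=1$, and $\esp e^{h(v)}=(1-o(1))e^{AN/2}/\pi_j$. Take $b_u=2^{-N_j}\sum_vb_v\,\esp e^{h(v)}$, which is $e^{-\z_{j-1}N+O(s_0)}$. Then $M_u$ is a combination of the $M_v$ with independent coefficients whose means add up to $1$. Each coefficient is at most $e^{Cw}/(2^{N_j}\pi_j)\le e^{-\delta N}$, by~(\ref{eq:f2}). The next level is not frozen, so the $M_v$ are bounded in $L^2$. The claims on the mean and the variance follow.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop:tree}]
By Lemma~\ref{lm:ind}, $\Psi_o/(2^Nb_o)$ converges in law to $\M_0$, and $2^Nb_o=\Lambda e^{O(s_0)}$. If level $1$ is not frozen, $\M_0$ is deterministic and the convergence is almost sure, by the Borel--Cantelli lemma. By~(\ref{eq:limrec}), the first $n$ diagonal entries of $\M_0$ are the $\lambda_i^\rho$ times a common positive factor. With Lemma~\ref{lm:alg}, this gives the statements on $\psi$, and the convergence of $\bar\Phi_N$ to $\mathsf P(\M_0)$. It remains to identify $\esp\,\mathsf P(\M_0)$.

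In the limiting object, run a counter which moves from $i$ to $i+1$ at rate $\lambda_i$, collects the factor $g_i(\xi(t))$ at the time $t$ of this move, and stops at $n+1$. To a time interval associate the matrix of expected collected products, indexed by the initial and final values of the counter. These matrices multiply along consecutive intervals.

Let $j<j'$ be consecutive in $\A\cup\{0,k+1\}$. Parametrize a $j$-cell by the argument of $V_{j'}$, or by time if $j'=k+1$. For $j\in\A$ its length in this parameter is the corresponding jump of $V_j$. Condition on this length, on $\xi_1,\dots,\xi_j$ and on the marked cascade of the cell. What remains has stationary independent increments in the parameter. So the averaged matrix of a parameter interval of length $l$ is $e^{-l\Theta_j}$ for some $\Theta_j\in\K$.

If $j'=k+1$, then $\Theta_j$ is the average of $\mathsf K$ over the choice of a branch and over the fluid marks. Otherwise the jumps of $V_{j'}$ form a Poisson process with independent decorations, and $\Theta_j$ is a constant times the same average of
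\[
\int_0^\infty\esp\bigl(1-e^{-l\Theta_{j'}}\bigr)\,l^{-1-\a_{j'}}\,dl .
\]
Here $\esp$ is over the mark and the biased marked cascade of a $j'$-cell. By~(\ref{eq:pow}) and homogeneity, this integral is a constant times the expectation of $(Z\Theta_{j'})^{[\a_{j'}]}$ under the unbiased law. Comparing with~(\ref{eq:limrec}), we see by downward induction that $\M_j$ has the law of a constant times $Z\Theta_j$, for an unbiased cascade of total mass $Z$. The cascade of the $0$-cell is unbiased, since $\a_0=0$. So $\esp\,\mathsf P(\M_0)=\esp\,\mathsf P(\Theta_0)$, which is the right hand side of~(\ref{eq:treelim}).
\end{pf}

\section{A scaling limit for the GREM}\label{sec:lim}

We can now state the main result. Recall that $Y(t)=X(t\,t_N)$, with $\log t_N=\z N+O(\sqrt N)$. Almost sure statements hold for any coupling of the environments for different $N$.

\begin{theo}\label{teo:main}
Assume~(\ref{eq:casc}), $\beta\notin\{\beta_1,\dots,\beta_k\}$ and $\z\notin\{\z_1^*,\dots,\z_k^*\}$. For all $0<t_1<\dots<t_n$, as $N\to\infty$,
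\[
\bigl(q(Y(t_a),Y(t_b))\bigr)_{a<b}\ \Rightarrow\ \bigl(q_\infty(t_a,t_b)\bigr)_{a<b}
\]
under the law averaged over the environment, with $q_\infty$ as in Definition~\ref{df:lim}. If level $1$ is not frozen, the same convergence holds given the environment, for almost every environment.
\end{theo}

We need two lemmas. In both we fix a sequence of environments for which the conclusions of Section~\ref{sec:dir} hold for large $N$, and for which
\begin{equation}\label{eq:good}
\psi=\Lambda e^{O(s_0)},\qquad\psi(\lambda)/\psi\to\lambda^\rho\quad\mbox{for all }\lambda>0.
\end{equation}
In particular $\Delta=o(\psi)$ and $\psi\le2^Ne^{-\delta N}$. We start $Y$ from the uniform law on $\Sigma^\circ$, which changes its law by $o(1)$ in total variation, and write $E$ for its expectation. The functions $g_i:\Sigma\to[-1,1]$ are arbitrary, and all estimates are uniform in them.

\begin{lm}\label{lm:res}
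$E\prod_ig_i(Y({\bf t}_i))-\bar\Phi_N\to0$.
\end{lm}

\begin{pf}
Define $y_i:\Sigma\to\R$ by requiring that, for all $f$,
\begin{equation}\label{eq:y}
\E(y_i,f)+\lambda_i\la y_i,f\ra=\ell_i(f),\qquad\ell_1(f)=\psi f_o,\quad\ell_{i+1}(f)=\lambda_i\la g_iy_i,f\ra .
\end{equation}
These are resolvent equations. By reversibility and the Markov property, $E\prod_ig_i(Y({\bf t}_i))=\lambda_n\la g_ny_n,1\ra/\psi$. It is therefore enough to show that $\la|y_n-\bar y_n|,1\ra=o(\psi)$.

By Proposition~\ref{prop:comp}(b) and the definition of $\psi$,
\begin{equation}\label{eq:trace}
\psi f_o^2\le C(\E(f)+\|f\|^2)\quad\mbox{for all }f.
\end{equation}
Testing~(\ref{eq:y}) with $y_i$, we get successively $\E(y_i)+\|y_i\|^2\le C\psi$. We have $|y_i|\le y_i^+$, where $y_i^+$ is the solution for $g_1=\dots=g_n=1$. Test the equations of $y_1^+,\dots,y_i^+$ with a function $f\geq0$ and add them. This gives
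\begin{equation}\label{eq:tight}
\la|y_i|,f\ra\le C\bigl(\psi f_o+\sqrt{\psi\,\E(f)}\bigr).
\end{equation}
The same bounds hold for $\bar y_i$, with $\bE$ and $f(o)$ in place of $\E$ and $f_o$. Moreover $|\bar y_i|\le C$. Indeed $\bar y_1$ is $\psi/\psi(\lambda_1)$ times the minimizer defining $\psi(\lambda_1)$, which has values in $[0,1]$, and the maximum principle applies to the others. The tree version of~(\ref{eq:tight}) gives $\la|\bar y_i|,\chi\ra=o(\psi)$ for the function $\chi$ of Proposition~\ref{prop:comp}(c). So that proposition, applied to $\bar y_i/C$, provides functions $\hat y_i$ on $\Sigma$ with
\begin{equation}\label{eq:hat}
(\hat y_i)_o-\bar y_i(o)\to0,\qquad\E(\hat y_i)\le\bE(\bar y_i)+o(\psi),\qquad\|\hat y_i-\bar y_i\|^2=o(\psi).
\end{equation}

We show by induction that $\|y_i-\bar y_i\|^2=o(\psi)$. The function $y_i$ minimizes $\J_i(f)=\E(f)+\lambda_i\|f\|^2-2\ell_i(f)$, and $\bar y_i$ minimizes the analogous functional $\bar\J_i$ on $\G$. For $i>1$ the induction hypothesis allows us to replace $y_{i-1}$ by $\bar y_{i-1}$ in $\ell_i(f)$, at a cost $o(\psi)$, whenever $\|f\|^2\le C\psi$. Then Proposition~\ref{prop:comp}(b) and~(\ref{eq:hat}) give
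\begin{equation}\label{eq:chain}
\J_i(y_i)\geq\bar\J_i(Ry_i)-o(\psi)\geq\bar\J_i(\bar y_i)-o(\psi)\geq\J_i(\hat y_i)-o(\psi).
\end{equation}
Since $\J_i(\hat y_i)-\J_i(y_i)\geq\lambda_i\|\hat y_i-y_i\|^2$, the claim follows.

To pass from $L^2$ to $L^1$, fix a small $\lambda>0$. Let $y,\bar y$ be the solutions of the first equations in~(\ref{eq:y}) and~(\ref{eq:ybar}) with $\lambda$ in place of $\lambda_1$. The minima of the two functionals are $-\psi y_o$ and $-\psi^2/\psi(\lambda)$, and by~(\ref{eq:chain}) they differ by $o(\psi)$. So $f=y/y_o$ satisfies $f_o=1$ and $\E(f)+\lambda\|f\|^2=\psi/y_o\sim\lambda^\rho\psi$. Put $W=\{f\geq\frac12\}$ and $f^*=2|1-f|$. Then
\begin{equation}\label{eq:W}
m(W)\le C_\lambda\psi,\qquad f^*\geq\1_{\Sigma\setminus W},\qquad\E(f^*)\le5\lambda^\rho\psi,\qquad f^*_o\to0 .
\end{equation}
The last claim holds because the variance of $f$ on $\Sigma^\circ$ is at most $e^{Cs_0}2^{-N}\psi$, by Lemma~\ref{lm:poinc}. In the same way $\bar y/\bar y(o)$ gives a set $\bar W\subset T_k$ and a function in $\G$ with these properties on the tree. Use the Cauchy--Schwarz inequality on $W\cup\bar W$, and~(\ref{eq:tight}) and its tree version outside. We get $\la|y_n-\bar y_n|,1\ra\le o(\psi)+C\lambda^{\rho/2}\psi$, with $C$ independent of $\lambda$. Now let $\lambda\to0$.
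\end{pf}

\begin{lm}\label{lm:equi}
Let $\Phi_N(u_1,\dots,u_n)=E\prod_ig_i(Y(u_1+\dots+u_i))$. Let a compact box in $(0,\infty)^n$ and $\epsilon>0$ be given. For large $N$, $\Phi_N$ is within $\epsilon$, on this box, of a function whose Lipschitz constant is bounded by a deterministic constant independent of $N$.
\end{lm}

\begin{pf}
Let $P_t$ be the semigroup of $Y$ and $\varrho_t$ the density of $Y(t)$ with respect to $m$. Let $\mu$ be the spectral measure of $\varrho_0$ for minus the generator. Then~(\ref{eq:trace}) says that $\int(1+x)^{-1}\mu(dx)\le C/\psi$. Hence $\|\varrho_t\|$ and $\|\partial_t\varrho_t\|$ are $O(\psi^{-1/2})$, locally uniformly in $t>0$. Also
\[
\E\Bigl(\int_0^t\varrho_s\,ds\Bigr)=\int\frac{(1-e^{-tx})^2}x\,\mu(dx)\le C(1+t)/\psi .
\]
With $W$ and $f^*$ as in~(\ref{eq:W}), the probability that $Y(t)\notin W$ is at most
\[
Ef^*(Y(t))=f^*_o-\E\Bigl(\int_0^t\varrho_s\,ds,f^*\Bigr)\le o(1)+C\sqrt{(1+t)\lambda^\rho}.
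\]
For small $\lambda$, $\Phi_N$ is thus within $\epsilon$ of $\la\varrho_{u_1},g_1P_{u_2}g_2\cdots P_{u_n}(g_n\1_W)\ra$. This function has bounded derivatives on the box, because $\|\1_W\|^2\le C_\lambda\psi$ and the operators $P_u$ and $u\,\partial_uP_u$ are contractions of $L^2(m)$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{teo:main}]
The law of the overlap array is determined by the probabilities of the events $\bigcap_{a<b}\{q(Y(t_a),Y(t_b))\geq j_{ab}\}$, with $0\le j_{ab}\le k$. Fix such an array and put $j_{ba}=j_{ab}$. Let each mark consist of independent signs $\xi_{ab}=\xi_{ba}$, one for each pair, and take
\[
g_a(\s)=\prod_{b\ne a:\ j_{ab}\geq1}\xi_{ab}(\s|j_{ab}).
\]
The average of $\prod_ag_a(Y(t_a))$ over the marks is the indicator of the above event. The same is true in the limiting object.

Suppose that level $1$ is not frozen. By Proposition~\ref{prop:tree} and monotonicity in $\lambda$, (\ref{eq:good}) holds almost surely. Regard the probability of our event, given the environment, as a function of the increments of the times. By Proposition~\ref{prop:tree}, Lemma~\ref{lm:res} and Fubini's theorem, almost surely its Laplace transform converges at all rational points to that of the corresponding function for $q_\infty$. By Lemma~\ref{lm:equi}, every subsequence has a further subsequence that converges locally uniformly to a continuous function. The function for $q_\infty$ is continuous too, because fixed times almost surely avoid the closed sets ${\cal R}_j$. Uniqueness of Laplace transforms gives the convergence at all times.

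If level $1$ is frozen, every subsequence has a further subsequence along which~(\ref{eq:good}) holds almost surely. Along it, the conclusions of Lemmas~\ref{lm:res} and~\ref{lm:equi} can be averaged over the environment, by bounded convergence. The same argument then applies, with~(\ref{eq:treelim}).
\end{pf}

\subsection{Aging}

For $0<\a<1$ let
\[
{\rm Asl}_\a(x)=\frac{\sin\pi\a}\pi\int_0^xs^{\a-1}(1-s)^{-\a}\,ds .
\]
For $\theta>0$ put $\Pi_j(\theta)={\rm Asl}_{\rho_j}(1/(1+\theta))$ if $j\in\A$, with $\rho_j$ as in~(\ref{eq:rho}). Put also $\Pi_0=1$ and $\Pi_{k+1}=0$.

\begin{cor}\label{cor:age}
Under the assumptions of Theorem~\ref{teo:main}, let $1\le i\le k$, and let $j\le i<j'$ be consecutive elements of $\A\cup\{0,k+1\}$. Then for all $t,\theta>0$
\begin{equation}\label{eq:age}
\lim_{N\to\infty}\P\bigl(Y(t)|i=Y(t+\theta t)|i\bigr)=\Pi_{j'}(\theta)+\frac{1-\a_i}{1-\a_j}\,\bigl(\Pi_j(\theta)-\Pi_{j'}(\theta)\bigr).
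\end{equation}
In particular the limit is ${\rm Asl}_{\rho_i}(1/(1+\theta))$ if level $i$ is aging. If level $1$ is not frozen, (\ref{eq:age}) also holds almost surely for the probability given the environment.
\end{cor}

\begin{pf}
By the arcsine law for stable subordinators, $t$ and $t+\theta t$ are in the same $j$-cell with probability $\Pi_j(\theta)$, and likewise for $j'$. This settles the case $i=j$, and the case where $i$ is fluid, since then $\a_i=1$.

If $i$ is frozen, we need the probability that two branches sampled from the biased cascade agree down to level $i$. We use two standard facts about the unbiased cascade with parameters $\a_j,\dots,\a_l$ (see~\cite{P}, Chapter 2). Two sampled branches agree down to the generation with parameter $\a_i$ with probability $1-\a_i$. The normalized subcascades below the first generation are independent of the total masses they carry, and are i.i.d.\ with our biased law. So the required probability is $(1-\a_i)/(1-\a_j)$. For $j=0$ the first fact gives it directly.
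\end{pf}

\begin{rmk}
For small $\z$ all levels are aging, at any temperature. Then $\a_k=\z/A_k$ and $\a_{j-1}=\a_j^2a_j/(2a_{j-1})$, and Corollary~\ref{cor:age} gives $k$ distinct arcsine laws on a single time scale. No tuning of the parameters is needed for this.
\end{rmk}

\begin{rmk}
Let $k=2$ and $\beta>\beta_2$. Then $\z_1^*<\z_2^*$ exactly when $\beta\beta_1a_1<p_2\log2$. The threshold is the fine tuning temperature found in~\cite{FG} for random hopping. If the inequality holds and $\z_1^*<\z<\z_2^*$, the first level is frozen while the second one ages. For $i=1$ the limit~(\ref{eq:age}) is then $1-\a_1+\a_1{\rm Asl}_{\a_2}(1/(1+\theta))$, which does not vanish as $\theta\to\infty$.
\end{rmk}

We close with the energy and the time to reach equilibrium.

\begin{cor}\label{cor:eq}
Under the assumptions of Theorem~\ref{teo:main}, $H(Y(t))/N\to-\beta\sum_ja_j\a_j$ in probability for each $t>0$. Let $\z^*=\max_j\z_j^*$. The total variation distance between the law of $X(e^{\z N})$, given the environment, and the Gibbs measure tends in probability to $1$ for every $0<\z<\z^*$, and to $0$ for every $\z>\z^*$.
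\end{cor}

\begin{pf}
Passing to subsequences, we may assume~(\ref{eq:good}). Take $n=1$ and $g_1=\1_{T_k}$. Then $\bar\Phi_N=1$ for all $\lambda_1$. By Lemmas~\ref{lm:res} and~\ref{lm:equi}, $Y(t)\in T_k$ with probability tending to one, and this gives the energy.

If $\z>\z^*$, then $\A=\emptyset$, $\G$ consists of the constants, and $\psi=m(T_k)$. For any $g_1$ and $\lambda_1$, $\bar\Phi_N$ is the mean of $g_1$ under $m$ conditioned on $T_k$. The two lemmas are uniform in $g_1$, so the law of $Y(t)$ approaches this measure in total variation. So does the Gibbs measure, because $m(\Sigma\setminus T_k)\le\Delta=o(\psi)$ by Lemma~\ref{lm:cut}. In particular $H/N$ concentrates at $-\beta\sum_ja_j\bar\a_j$ under the Gibbs measure.

If $\z<\z^*$ is not critical, then $\a_j\le\bar\a_j$ for all $j$, with strict inequality for some $j$. So the energy separates the two measures. The critical values below $\z^*$ are covered because the distance is nonincreasing in time.
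\end{pf}

\begin{rmk}
For $k\geq2$, (\ref{eq:rec}) shows that $\z^*$ is strictly smaller than $\beta\sum_ja_j\beta_j$, the exponent of the upper bound of~\cite{NF} on the relaxation time. Corollary~\ref{cor:eq} concerns the uniform initial law, and does not determine the spectral gap.
\end{rmk}

\end{document}
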